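\documentclass[11pt]{amsart}
\usepackage{latexsym,amssymb}
\usepackage{hyperref}

\newcommand\E{\mathbb{E}}
\newcommand\Prob{\mathbb{P}}
\newcommand\F{\mathbb{F}}
\newcommand\one{\mathbf{1}}
\newcommand\lam{\lambda}
\newcommand\rk{{\sc Remark.} }
\newcommand\rks{{\sc Remarks.} }

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}

\title[Fractional edge-decompositions of dense hypergraphs]{Fractional edge-decompositions of dense hypergraphs: the dependence on degree and uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study when a dense $t$-uniform hypergraph $G$ is a nonnegative combination of copies of an arbitrary $t$-uniform hypergraph $H$. If $H$ has maximum degree $\Delta$, we show that codegree density $1-c(t)/\Delta$ is enough, as soon as $G$ has $|V(H)|/c(t)$ vertices. The order $1/\Delta$ is best possible for every $t$. We also show that $c(t)$ must be exponentially small in $t$, already when $H$ is the clique on $t+1$ vertices. The proofs use trades inside a random blow-up of $H$, and a convolution operator on the hypercube with no small eigenvalue but a very large inverse.
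\end{abstract}

\maketitle
\hrule

\section{\bf Introduction}

Let $t\ge 2$ be an integer. A $t$-{\em graph} $G$ consists of a finite set of vertices and a family of $t$-subsets, called {\em edges}. We write $|G|$ for the number of edges, and $K_k^t$ for the complete $t$-graph, or {\em clique}, on $k$ vertices. The {\em degree} of a vertex is the number of edges containing it. As in \cite{Dukes}, a $t$-graph on $v$ vertices is $(1-\epsilon)$-{\em dense} if every set of $t-1$ vertices lies in at least $(1-\epsilon)(v-t+1)$ edges.

Let $H$ be a $t$-graph with at least one edge. A {\em fractional $H$-decomposition} of $G$ assigns nonnegative weights to the copies of $H$ in $G$, so that the copies through any edge have total weight $1$. These conditions have integer coefficients, so it does not matter whether the weights are real or rational.

Let $\epsilon(H)$ be the supremum of those $\epsilon$ for which all sufficiently large $(1-\epsilon)$-dense $t$-graphs have a fractional $H$-decomposition. A clique has such a decomposition whenever it contains $H$. Hence
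\begin{equation}\label{mono}
\epsilon(H)\ge\epsilon(K_k^t)\quad\text{if $H$ has at most $k$ vertices,}
\end{equation}
and work on $\epsilon(H)$ has concentrated on cliques.

For graphs, Montgomery \cite{Montgomery} proved that $\epsilon(K_k)\ge 1/(100k)$, which has the right order. Delcourt and Postle \cite{DP} recently proved Nash-Williams' conjecture, and with it $\epsilon(K_3)=1/4$. For general $t$, the first bound is due to Yuster \cite{Yuster}. Dukes \cite{Dukes} used the Johnson scheme to show that
\begin{equation}\label{dukes}
\epsilon(K_k^t)\ge \tfrac12\cdot 3^{-t}\binom{k}{t}^{-2}.
\end{equation}
For fixed $t$, the order $k^{-2t}$ was improved to $k^{-(2t-1)}$ by Barber, K\"uhn, Lo, Montgomery and Osthus \cite{BKLMO}, and to $k^{-(t-1)-o(1)}$ by Delcourt, Lesgourgues and Postle \cite{DLP}. The exponent $t-1$ cannot be lowered; see \cite{GKO}.

These results leave two questions open. The first concerns general $H$. The bound (\ref{mono}) deteriorates with the order of $H$, however sparse $H$ may be. If $H$ has maximum degree $\Delta$, one can try instead to colour it with $(t-1)\Delta+1$ colours so that all edges are rainbow, and to use a clique on the colours. That route cannot do better than about $\Delta^{-(t-1)}$, whereas a single copy of $H$ can be found greedily whenever $\epsilon<1/\Delta$. Our main result says that decomposing costs only a constant factor more than this.

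\begin{thm}\label{main}
For each $t\ge2$ there exists $c=c(t)>0$ with the following property. Let $H$ be a $t$-graph of maximum degree $\Delta\ge1$, and let $G$ be a $(1-c/\Delta)$-dense $t$-graph on $v\ge |V(H)|/c$ vertices. Then there is a random embedding of $H$ in $G$ under which the image of each edge of $H$ is a uniformly distributed edge of $G$. In particular, $G$ has a fractional $H$-decomposition.
\end{thm}

For the last statement, weight each copy of $H$ by $|G|/|H|$ times its probability. Note that $H$ may have a constant fraction of the order of $G$. When $H$ is fixed and $v\to\infty$, the theorem of R\"odl, Schacht, Siggers and Tokushige \cite{RSST} turns the fractional decomposition into edge-disjoint copies of $H$ covering all but $o(v^t)$ edges. A clique has $\Delta=\binom{k-1}{t-1}$, so one special case removes the $o(1)$ from the exponent in \cite{DLP}. This is the fractional form of a conjecture of Glock, K\"uhn and Osthus \cite{GKO}.

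The order of $\Delta$ in Theorem~\ref{main} is correct for every $t$.

\begin{thm}\label{sharp}
For each $t\ge2$ and every sufficiently large multiple $\Delta$ of $t$, there is a $t$-graph $H$ of maximum degree $\Delta$ with $\epsilon(H)\le 2^t/\Delta$.
\end{thm}

Therefore the infimum of $\epsilon(H)$ over $t$-graphs of maximum degree at most $\Delta$ is $\Theta_t(1/\Delta)$.

The second question concerns the dependence on $t$. The original version of \cite{Dukes} claimed a bound like (\ref{dukes}) without the exponential factor, which entered only with the corrigendum. One might suspect that it is an artifact. Indeed, when $k=t+1$ and $\epsilon\ll 1/t$, all edges lie in nearly the same number of cliques. We show that an exponential factor is nevertheless necessary.

\begin{thm}\label{expo}
For all sufficiently large $t$ and all $k>t$, we have $\epsilon(K_k^t)\le 2^{-t/500}$.
\end{thm}

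With (\ref{dukes}), this gives $\epsilon(K_{t+1}^t)=2^{-\Theta(t)}$. Since $K_{t+1}^t$ has maximum degree $t$, it also shows that $c(t)$ must decay at least exponentially.

To prove Theorem~\ref{main}, we choose two candidate images for each vertex of $H$, so that every selection from the candidates is an embedding. A uniform selection has nearly the desired distribution on each edge. We remove the error exactly, first on single vertices, then on pairs, and so on, by occasionally biasing the parity of the selection on a subset of an edge. Such a bias is an octahedral trade in the sense of Graver and Jurkat \cite{GJ}. Local corrections of clique weights are used in \cite{BKLMO}, and the closest earlier argument is that of \cite{DLP}, where vertices are sampled with a bias which is invisible on proper subsets of a missing edge.

The construction is given in Sections 2 and 3. Its main difficulty is that a vertex lies in $\Delta$ edges, so the {\em sum} of the errors at a vertex must be small. We prove this in Section 4 by comparing several independent copies of the construction. Theorems~\ref{sharp} and~\ref{expo} are proved in Sections 5 and 6.

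\section{\bf Boxes and trades}

Let $U$ be the vertex set of $H$ and let $V$ be a $v$-set. We call elements of $U$ {\em sites} and elements of $V$ {\em values}. For $S\subseteq U$, a {\em line} in $V^S$ is obtained by fixing all coordinates but one. The operator $E_u$ averages a function over its coordinate $u$, and $E_A=\prod_{u\in A}E_u$. A random tuple $x_S\in V^S$ has {\em density} $\nu$ if $\Prob(x_S=a)=\nu(a)v^{-|S|}$ for all $a$.

Our argument makes no use of the fact that all edges of $H$ are sent to the same host. We prove the following more general statement.

\begin{thm}\label{marginal}
For each $t\ge2$ there exists $\eta>0$ with the following property. Let $H$ be a $t$-graph on $U$ with maximum degree $\Delta\ge1$. Put $\epsilon=\eta/\Delta$, and let $v\ge\max\{|U|/\eta,\,1/\epsilon\}$. Suppose each edge $e$ is given a set $B_e\subseteq V^e$ and a density $\mu_e$ on $V^e$ such that
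\begin{enumerate}
\item $B_e$ meets each line in at most $\epsilon v$ points;
\item $\mu_e(a)=0$ if $a\in B_e$ or $a$ has a repeated entry, and $|\mu_e(a)-1|\le\epsilon$ otherwise;
\item any two densities $\mu_e,\mu_{e'}$ have the same marginal on $e\cap e'$.
\end{enumerate}
Then there is a random injection $x:U\to V$ such that $x_e$ has density $\mu_e$ for every edge $e$.
\end{thm}

We keep these hypotheses through Section 4. Constants implicit in $O(\cdot)$ depend only on $t$, and $\eta$ is chosen small enough with respect to all of them.

A {\em face} is a nonempty subset of an edge of $H$. Each site lies in at most $2^t\Delta$ faces. By (c), each face $S$ has a well defined marginal density $\mu_S$.

There are two kinds of {\em constraints}. Each edge $e$ is a constraint, with forbidden set $B_e$ and {\em rate} $\epsilon$. Each pair of sites is a constraint, with forbidden set the diagonal and rate $1/v\le\epsilon$. The rate bounds the forbidden fraction of any line, and
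\begin{equation}\label{rates}
\text{the constraints containing a given site have total rate at most }2\eta.
\end{equation}
A tuple in $V^A$ is {\em admissible} if it violates no constraint contained in $A$. Averaging (b) over the coordinates outside a face $S$ gives
\begin{equation}\label{flat}
\mu_S(a)=1+O(\epsilon)\ \text{ if $a$ is admissible},\qquad \mu_S(a)=0\ \text{ otherwise}.
\end{equation}

Consider a pair $y=(y^0,y^1)\in V^A\times V^A$. Its {\em entries} are the $2|A|$ values $y_u^i$. Its {\em corners} are the tuples $y^\sigma=(y_u^{\sigma_u})_{u\in A}$, for $\sigma\in\{0,1\}^A$. We call $y$ a {\em box} on $A$ if all its corners are admissible. Let $z$ be a uniformly random box on $U$.

\begin{lemma}\label{box}
Boxes on $U$ exist, and $z$ has the following properties.
\begin{enumerate}
\item Conditional on all other entries, any entry of $z$ is uniform on a set of at least $(1-2^t\eta)v$ values.
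\item If $y$ is a box on a face $S$, then $\Prob(z_S=y)\ge(1-O(\eta))v^{-2|S|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
An entry lies in at most $2^{t-1}$ corners of each constraint at its site. By (\ref{rates}), the other entries exclude at most $2^t\eta v$ values for it. This proves (a), and shows that a box can be built greedily.

Given the entries outside $S$, the box $z_S$ is uniform on a set of size at most $v^{2|S|}$. This set contains $y$, unless substituting $y$ for $z_S$ violates a constraint meeting both $S$ and $U\setminus S$. Any tuple which could cause this has an entry outside $S$. By (a) and (\ref{rates}), it happens with probability $O(\eta)$.
\end{proof}

We use (a) in the following form. Conditional on any set of entries, any $n$ further entries take prescribed values with probability at most $(2/v)^n$. Also, a tuple containing an unconditioned entry violates a given constraint with probability at most twice the rate. We refer to these two facts by saying that $z$ is {\em spread}.

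Now let $S$ be a face. For a function $g$ on $V^S\times V^S$, define $\partial g$ on $V^S$ by
$$\partial g(a)=\sum_{\sigma\in\{0,1\}^S}(-1)^{|\sigma|}\,\E[\,g(y)\mid y^\sigma=a\,],$$
where $y$ is uniform on $V^S\times V^S$ and $|\sigma|=\sum_u\sigma_u$. So $\partial g$ is a combination of octahedral trades, one for each $y$. The next lemma says that trades on boxes can correct any error whose marginals vanish.

\begin{lemma}\label{trade}
Suppose $h:V^S\to\mathbb{R}$ vanishes on inadmissible tuples, and $E_uh=0$ for every $u\in S$. Then $h=\partial g$ for some $g$ which is supported on boxes and satisfies
$$|g(y)|\le|h(y^0)|+O(\epsilon)\|h\|_\infty.$$
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the space of all such functions $h$. For $h\in\mathcal Z$, put $Lh=\partial g_h$, where $g_h(y)=h(y^0)$ if $y$ is a box and $g_h(y)=0$ otherwise. Then $Lh$ vanishes on inadmissible tuples. Pairing terms which differ only in $\sigma_u$ shows that $E_uLh=0$. Hence $L$ maps $\mathcal Z$ to itself.

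Without the restriction to boxes, the same formula would give $\sum_{A\subseteq S}(-1)^{|A|}E_Ah=h$. If $a$ is admissible and $y^\sigma=a$, then any violation in $y$ involves an entry outside this corner. So $y$ fails to be a box with conditional probability $O(\epsilon)$. It follows that $\|h-Lh\|_\infty=O(\epsilon)\|h\|_\infty$. Therefore $L$ is invertible on $\mathcal Z$, and $h'=L^{-1}h$ satisfies $\|h'-h\|_\infty=O(\epsilon)\|h\|_\infty$. Take $g=g_{h'}$.
\end{proof}

\section{\bf Proof of the main theorem}

Order the faces so that smaller ones come first. We shall choose, for each face $S$, a function $p_S:V^S\to[0,1]$ and a function $b_S$ from the boxes on $S$ to $[-1,1]$. They define a random injection as follows.
\begin{itemize}
\item Choose the random box $z$.
\item Given $z$, let each face $S$ {\em ring} independently with probability $p_S(z_S^0)$. Call $S$ {\em active} if it rings and no earlier face meeting it rings. The active faces are pairwise disjoint.
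\item Independently on each active face $S$, choose $\sigma_S\in\{0,1\}^S$ with probability
$$2^{-|S|}\bigl(1+b_S(z_S)(-1)^{|\sigma_S|}\bigr).$$
At all other sites, choose $\sigma_u$ uniformly and independently. Output the corner $x=z^\sigma$.
\end{itemize}
The output is always admissible. On a proper subset of an active face, the bits are uniform. So the law of the bits on a face $T$ is affected only by the active faces {\em contained} in $T$.

At {\em stage} $s$, only faces of size at most $s$ may ring. We choose the functions stage by stage so that, for constants $C_s$ depending only on $t$, the following hold at stage $s$.
\begin{itemize}
\item[(I)] The tuple $x_S$ has density $\mu_S$ whenever $|S|\le s$.
\item[(II)] We have $p_S\le C_s\eta$ whenever $|S|\le s$.
\item[(III)] For every face $T$ and every $a\in V^T$,
$$\sum_{S\supsetneq T,\ |S|\le s}(E_{S\setminus T}\,p_S)(a)\le C_s\eta.$$
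\end{itemize}
Here and below, $S$ ranges over faces. At stage $0$ there is nothing to prove. The estimate needed to continue is stated next; its proof occupies Section 4.

\begin{prop}\label{error}
Let $1\le s\le t$, and suppose {\rm(I)--(III)} hold at stage $s-1$. Let $\nu_S$ be the density of $x_S$ at that stage, and put $h_S=\mu_S-\nu_S$.
\begin{enumerate}
\item If $|S|=s$, then $\|h_S\|_\infty=O(\eta)$.
\item If $T$ is a face with $|T|<s$ and $a\in V^T$, then
$$\sum_{S\supset T,\ |S|=s}(E_{S\setminus T}|h_S|)(a)=O(\eta).$$
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{marginal}]
Suppose stage $s-1$ is complete. For $|S|=s$, put
$$p_S=2^{s+1}(|h_S|+\epsilon).$$
Then (II) and (III) hold at stage $s$, by Proposition~\ref{error} and because $\Delta\epsilon=\eta$. In particular $p_S\le1$. The new faces do not affect whether smaller faces are active, so (I) persists for $|S|<s$.

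Fix $S$ of size $s$. For a box $y$ on $S$, let
$$\pi_S(y)=v^{2s}\,\Prob(z_S=y,\text{ and no earlier face meeting $S$ rings}).$$
This does not depend on any of the functions $b$. Condition on $z_S=y$. By (II), the expected number of ringing faces contained in $S$ is $O(\eta)$. If a face $S'$ meets $S$ in a nonempty set $T\ne S'$, then it rings with probability at most $2^t(E_{S'\setminus T}\,p_{S'})(y_T^0)$, since $z$ is spread. By (III), these probabilities sum to $O(\eta)$. With Lemma~\ref{box}(b), we obtain $\pi_S(y)\ge 1/2$.

The conditional law of the bits on $S$ differs between stages $s-1$ and $s$ only when $S$ is active. In that case no proper subset of $S$ rings, so the bits on $S$ were uniform at stage $s-1$. Hence the new density of $x_S$ is
\begin{equation}\label{new}
\nu_S+2^{-s}\,\partial f,\qquad\text{where } f(y)=\pi_S(y)\,p_S(y^0)\,b_S(y)
\end{equation}
on boxes, and $f=0$ elsewhere.

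The function $h_S$ vanishes on inadmissible tuples. Its marginals vanish by (I); when $s=1$ this just says that both densities have mean $1$. By Lemma~\ref{trade} and Proposition~\ref{error}(a), we can write $h_S=\partial g$, where $g$ is supported on boxes and $|g(y)|\le|h_S(y^0)|+\epsilon$. Put
$$b_S(y)=\frac{2^sg(y)}{\pi_S(y)\,p_S(y^0)}.$$
Then $|b_S|\le1$, and (\ref{new}) equals $\nu_S+h_S=\mu_S$. This gives (I) at stage $s$. Stage $t$ is the required injection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $c=\eta/(4t^2)$ and $\epsilon=\eta/\Delta$. If $G$ is complete, a uniformly random injection works. Otherwise some $(t-1)$-set lies in a non-edge, which forces $v\ge\Delta/c$. So $v$ is large enough for Theorem~\ref{marginal}.

Let $B_e$ consist of all orderings of non-edges of $G$, and let $\mu_e$ be the density of a uniformly random ordered edge of $G$. Condition (a) is the density hypothesis, and (c) holds by symmetry. The fraction of $t$-tuples which are ordered edges is at least $1-c/\Delta-\binom t2/v\ge1-\epsilon/4$. This gives (b), and Theorem~\ref{marginal} applies.
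\end{proof}

\section{\bf Estimates for the error}

We now prove Proposition~\ref{error}. When $s=1$, part (b) is vacuous, and part (a) follows from (\ref{flat}) and Lemma~\ref{box}. So let $s\ge2$, and consider the process at stage $s-1$.

It is convenient to generate the process from the box $z$ and independent uniform variables in $[0,1]$: one variable $\xi_R$ for each face $R$ with $|R|<s$, and one variable $\tau_u$ for each site. The face $R$ rings when $\xi_R<p_R(z_R^0)$. The bits on an active face $R$ are a function of $z_R$ and $(\tau_u)_{u\in R}$. Any other bit $\sigma_u$ is a function of $\tau_u$.

Take $s$ independent copies of all these data, with outputs $x^{(1)},\dots,x^{(s)}$. Each site $u$ now carries $2s$ entries, and their joint law is still spread. Let $Z_u$ be the set of values among the entries at $u$. We call a set of sites $R$ a {\em link} if either
\begin{itemize}
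\item $R$ is a constraint, and some tuple in $\prod_{u\in R}Z_u$ violates it; or
\item $R$ is a face with $|R|<s$, and $\xi_R^{(j)}<p_R(a)$ for some copy $j$ and some $a\in\prod_{u\in R}Z_u$.
\end{itemize}
The connected components of $U$ under the links are called {\em clusters}. Let $\mathcal C_S$ be the event that $S$ lies within one cluster. Finally, let $N_u(w)$ be $v$ times the number of entries at $u$ equal to the value $w$.

The next lemma shows that only connected configurations contribute to the error. The use of roots of unity is a known device for cumulants \cite{Good}, and exchanging clusters between independent copies is familiar from disagreement percolation \cite{vdB}.

\begin{lemma}\label{rotate}
If $S$ is a face of size $s$ and $a\in V^S$ is admissible, then
$$|h_S(a)|\le\E\Bigl[\one(\mathcal C_S)\prod_{u\in S}N_u(a_u)\Bigr]+O(\epsilon).$$
\end{lemma}

\begin{proof}
Let $\zeta=e^{2\pi i/s}$, and put
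$$Y=\prod_{u\in S}\ \sum_{j=1}^s\zeta^j\,v\,\one(x_u^{(j)}=a_u).$$
By independence of the copies,
$$\E Y=\sum_{r:S\to\{1,\dots,s\}}\zeta^{\sum_ur(u)}\prod_{j=1}^s\nu_{r^{-1}(j)}(a),$$
where each density is evaluated on the relevant part of $a$, and $\nu_\emptyset=1$. The $s$ constant maps $r$ each contribute $\nu_S(a)$. For any other map, the product is $1+O(\epsilon)$ by (I) and (\ref{flat}). The coefficients sum to $(\sum_j\zeta^j)^s=0$. Using (\ref{flat}) once more,
\begin{equation}\label{EY}
\E Y=s(\nu_S(a)-1)+O(\epsilon)=-s\,h_S(a)+O(\epsilon).
\end{equation}

Fix $u_0\in S$ and a set $K\subseteq U$ with $u_0\in K$ and $S\not\subseteq K$. Consider the event that $K$ is the cluster of $u_0$. On this event, shift the copy index cyclically by one on all entries and variables $\tau_u$ at sites of $K$, and on all variables $\xi_R$ with $R\subseteq K$.

This operation does not change the sets $Z_u$, the links or the clusters. It produces $s$ boxes again, because a constraint meeting both $K$ and its complement is not a link. Since the boxes are uniform, the operation is a measure-preserving bijection of the event.

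A face meeting both $K$ and its complement rings in no copy, before or after the shift. So the outputs on $K$ are shifted, and the outputs elsewhere are unchanged. Thus $Y$ is multiplied by $\zeta^{|K\cap S|}\ne1$, and $Y$ has integral zero over the event.

Summing over $K$ gives $\E Y=\E[\one(\mathcal C_S)Y]$. Since $|Y|\le\prod_{u\in S}N_u(a_u)$, the lemma follows from (\ref{EY}).
\end{proof}

For $a\in V^T$, a {\em pinning} of $a$ is an event of the following form: at each $u\in T$, one specified entry equals $a_u$. There are $(2s)^{|T|}$ pinnings, each of probability at most $(2/v)^{|T|}$. We discard those of probability zero.

The average of $N_u(w)$ over $w\in V$ is $2s$, and $h_S$ vanishes on inadmissible tuples. Therefore Lemma~\ref{rotate} gives
\begin{equation}\label{pin}
(E_{S\setminus T}|h_S|)(a)\le O(1)\sum_{\Pi}\Prob(\mathcal C_S\mid\Pi)+O(\epsilon)
\end{equation}
for every nonempty $T\subseteq S$ and $a\in V^T$, where $\Pi$ runs over the pinnings of $a$. It remains to show that links are rare.

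\begin{lemma}\label{step}
Let $\emptyset\ne T\subseteq A\subseteq U$. Condition on all entries at sites of $A$, and on all variables $\xi_R^{(j)}$ with $R\subseteq A$. Then the expected number of links $R\not\subseteq A$ with $R\cap A=T$ is $O(\eta)$.
\end{lemma}

\begin{proof}
For each $R$, there are at most $(2s)^t$ ways to choose an entry at each of its sites. The chosen entries on $R\setminus T$ are unconditioned, and hence spread. So a constraint $R$ becomes a link with probability $O(1)$ times its rate. The total is $O(\eta)$ by (\ref{rates}).

A face $R$ becomes a link of the second kind with probability at most
$$s\,(4s)^t\sum_{a\in\prod_{u\in T}Z_u}(E_{R\setminus T}\,p_R)(a).$$
There are $O(1)$ tuples $a$ in this sum. For each of them, the sum over $R$ is $O(\eta)$ by (III).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{error}]
For (a), we may assume that $a\in V^S$ is admissible. Condition on a pinning of $a$. Since $s\ge2$, the event $\mathcal C_S$ requires some link to meet $S$. By Lemma~\ref{step} with $A=S$, a link meeting $S$ but not contained in it exists with probability $O(\eta)$.

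There are $O(1)$ possible links inside $S$. Each is of the second kind with probability $O(\eta)$, by (II). A link of the first kind inside $S$ must use an unpinned entry, because $a$ is admissible, so it has probability $O(\epsilon)$. Now (\ref{pin}) with $T=S$ proves (a).

For (b), condition on a pinning $\Pi$ of $a\in V^T$. Let $W$ be the set of sites outside $T$ whose cluster meets $T$. If $S\supsetneq T$ and $\mathcal C_S$ occurs, then $S\setminus T\subseteq W$. So there are at most $|W|^t$ such faces $S$. The terms $O(\epsilon)$ in (\ref{pin}) sum to $O(\Delta\epsilon)=O(\eta)$. It therefore suffices to prove
\begin{equation}\label{moment}
\E[\,|W|^t\mid\Pi\,]=O(\eta).
\end{equation}

Given links $R_1,\dots,R_n$ with $n\ge1$, put $A_0=T$ and $A_j=A_{j-1}\cup R_j$. Call the index $j$ a {\em jump} if $j=1$ or $R_j\cap A_{j-1}\not\subseteq R_{j-1}$. Call the sequence a {\em chain} if it has at most $t$ jumps, and each $R_j$ meets $A_{j-1}$ without being contained in it.

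Any $t$ sites of $W$ are covered by a chain. To see this, take the sites in turn. Whenever the next one is not yet covered, append a shortest path of links leading to it from the current set $A_j$. By minimality, each link in this path adds a new site. Also, each link after the first meets the sites already covered only inside its predecessor. So each path creates at most one jump.

We count chains of length $n$. There are at most $(n+1)^t$ choices for the set of jumps. Given $R_1,\dots,R_{j-1}$, the intersection $R_j\cap A_{j-1}$ has at most $(tn+1)^t$ possible values at a jump, and at most $2^t$ otherwise. Both $\Pi$ and the event that $R_1,\dots,R_{j-1}$ are links are determined by the data on $A_{j-1}$. So Lemma~\ref{step} applies at every step. For some $C=C(t)$, the expected number of chains of length $n$ is thus at most $(n+1)^t(tn+1)^{t^2}(C\eta)^n$.

Each such chain covers at most $(tn)^t$ elements of $W^t$. Hence
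$$\E[\,|W|^t\mid\Pi\,]\le\sum_{n\ge1}(tn)^t(n+1)^t(tn+1)^{t^2}(C\eta)^n=O(\eta)$$
when $\eta$ is small enough. This proves (\ref{moment}).
\end{proof}

\section{\bf The dependence on $\Delta$}

The obstruction here is a variance bound. It extends the standard example for triangles, which is built on two halves of the vertex set.

\begin{proof}[Proof of Theorem~\ref{sharp}]
Put $m=(t-1)\Delta+1$, so that $m\equiv1\pmod{t(t-1)}$. For large $\Delta$, Wilson's theorem \cite{Wilson} gives a $t$-graph $H$ on $m$ vertices in which every pair lies in exactly one edge. It is $\Delta$-regular and has $m\Delta/t$ edges.

Let $f:V\to\{1,-1\}$ take each value equally often. For a $t$-set $T$, put
$$w(T)=\sum_{\{x,y\}\subseteq T}f(x)f(y).$$
The sum of $w$ over the edges of a copy of $H$ with vertex set $X$ is
$$\tfrac12\Bigl(\sum_{x\in X}f(x)\Bigr)^2-\frac m2\ge-\frac m2.$$
Consequently, if $G$ has a fractional $H$-decomposition, then the average of $w$ over its edges is at least $-t/(2\Delta)$.

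The average of $w$ over all $t$-sets is $o(1)$ as $v\to\infty$. Form $G$ by deleting each $t$-set on which $f$ is constant, independently with probability $\epsilon=2^t/\Delta$. With high probability, $G$ is $(1-\epsilon)$-dense and the average of $w$ over its edges is at most
$$-\epsilon\,2^{1-t}\binom t2+o(1)=-\frac{t(t-1)}{\Delta}+o(1).$$
So $G$ has no fractional $H$-decomposition.
\end{proof}

\section{\bf The dependence on $t$}

By (\ref{mono}), it is enough to prove Theorem~\ref{expo} for $k=t+1$. Put $N=\lfloor t/20\rfloor$, and let $e_1,\dots,e_N$ be the standard basis of $\F_2^N$. Write $|a|$ for Hamming weight.

Let $\omega$ be a random vector which is $0$ with probability $1/5$, and otherwise is $e_l+e_{l'}$ with $l,l'$ independent and uniform. Denote its law by $\lam$ and its support by $\Omega$. Every point of $\Omega$ has probability at least $N^{-2}$. The eigenvalues of convolution with $\lam$ are
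\begin{equation}\label{eig}
\theta_z=\E(-1)^{z\cdot\omega}=\frac15+\frac45\Bigl(1-\frac{2|z|}{N}\Bigr)^2\ge\frac15\qquad(z\in\F_2^N).
\end{equation}
Nevertheless, this operator is almost singular in the maximum norm. That is a finite form of the Wiener--Pitt phenomenon of harmonic analysis; see \cite{Nikolski}.

\begin{lemma}\label{kernel}
Let $\delta=(3/4)^{N/9-4}$. For large $N$, there is a function $\phi:\F_2^N\to[-1,1]$ such that $\phi(0)=1$ and $|\E\,\phi(a+\omega)|\le\delta$ for every $a$.
\end{lemma}

\begin{proof}
Put $J=\lfloor N/9\rfloor$. Define $g_0=1$, $g_1=1/2$, and
$$(N-j)g_{j+1}=\frac N2\,g_j+j\,g_{j-1}\qquad(1\le j<J).$$
Then $0<g_j\le(3/4)^j$ by induction, since $(\frac38+\frac19)/\frac89<(\frac34)^2$.

Let $f(a)=i^{|a|}g_{|a|}$ for $|a|\le J$, where $i^2=-1$, and let $f(a)=0$ otherwise. Put $Pf(a)=\frac1N\sum_lf(a+e_l)$. The recurrence says that $Pf(a)=\frac i2f(a)$ when $|a|<J$. So for $|a|\le J-2$,
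$$\E f(a+\omega)=\tfrac15f(a)+\tfrac45P^2f(a)=0.$$
For $|a|\ge J-1$, we have $|a+\omega|\ge J-3$, and hence $|f(a+\omega)|\le(3/4)^{J-3}\le\delta$. Take $\phi$ to be the real part of $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{expo}]
Define a symmetric function on $\Omega^t$ by
$$\beta(\omega_1,\dots,\omega_t)=1-3\,\E_\omega\,\phi(\omega_1+\dots+\omega_t+\omega).$$
Its values lie in $[1-3\delta,1+3\delta]$. Label $v$ vertices by elements of $\Omega$, with proportions tending to $\lam$ as $v\to\infty$. Let each $t$-set be an edge of $G$ independently, with probability $\beta/(1+3\delta)$ evaluated at its labels.

With high probability, $G$ is $(1-7\delta)$-dense, and the labels of a uniformly random ordered edge have a law tending to a multiple of $\beta\lam^{\otimes t}$. Fix such a $G$ for each large $v$. Since $\log_2(4/3)>180/500$, we have $7\delta<2^{-t/500}$ for large $t$.

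Suppose that infinitely many of these $t$-graphs have a fractional $K_{t+1}^t$-decomposition. In each one, choose a clique with probability proportional to its weight, order it at random, and read off its labels. Omitting any one position leaves the labels of a uniformly random ordered edge. Passing to a convergent subsequence and rescaling, we obtain a function $\Phi\ge0$ on $\Omega^{t+1}$ whose $\lam$-average over any one coordinate is $\beta$. In particular, $\Phi\le2N^2$.

Now let $\omega_0,\dots,\omega_t$ be independent with law $\lam$, and write $\Sigma$ for their sum. Put
$$g=\Phi-1+3\phi(\Sigma).$$
Then $|g|\le2N^2+4$, and the average of $g$ over any one coordinate is zero. So for each $z\in\F_2^N$,
$$\E\bigl[g\,(-1)^{z\cdot\Sigma}\bigr]=\E\Bigl[g\prod_{j=0}^t\bigl((-1)^{z\cdot\omega_j}-\theta_z\bigr)\Bigr].$$
The factors in the product are independent. Each has mean absolute value $1-\theta_z^2$, which is at most $24/25$ by (\ref{eig}). Averaging over $z$ gives
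$$\bigl|\E[g\,\one(\Sigma=0)]\bigr|\le(2N^2+4)(24/25)^{t+1}.$$
On the other hand, $\Prob(\Sigma=0)=2^{-N}\sum_z\theta_z^{t+1}\ge2^{-N}$. Since $\Phi=g-2$ whenever $\Sigma=0$,
$$0\le\E[\Phi\,\one(\Sigma=0)]\le(2N^2+4)(24/25)^{20N}-2\cdot2^{-N}.$$
As $(24/25)^{20}<0.45$, the right side is negative for large $N$. This contradiction completes the proof.
\end{proof}

\rks
The constants in Sections 3 and 4 compound from one stage to the next, and we have not shown that $c(t)$ can be taken as large as $2^{-O(t)}$. We do not know whether maximum degree can be replaced by degeneracy in Theorem~\ref{main}, or whether density $1-c(t)/\Delta$ yields an exact $H$-decomposition of every large $t$-graph satisfying the divisibility conditions. Our methods also do not determine the exact value of $\epsilon(K_k)$ for $k\ge4$.

\end{document}
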